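\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ov}{\overline}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{A Manin--Mumford theorem for the \'etale Abel--Jacobi map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the locus where the $\ell$-adic Abel--Jacobi invariant of a family of algebraic cycles is torsion, over a base of any dimension. We show that its points of bounded degree, or of bounded ramification at one place above $\ell$, can be Zariski dense only in subvarieties along which the normal function is of a special kind. This gives comparison theorems with Griffiths' Abel--Jacobi map, and versions of the theorems of Ceresa and Griffiths for all points of bounded degree in a Zariski open set.
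\end{abstract}

\section{Introduction}

Let $k\subset\C$ be a number field, $S$ a smooth quasi-projective variety over $k$, and $\pi:X\ra S$ a smooth projective morphism with connected fibers. Let $Z$ be a flat family of cycles of codimension $i$, homologically trivial on the fibers, and put $H=R^{2i-1}\pi_*\Q(i)$. Hodge theory attaches to $Z$ a normal function $\nu$, with a cohomology class $[\nu]\in H^1(S(\C),H)$. \'Etale cohomology attaches to each $s\in S(\ov k)$ and each prime $\ell$ a class
$$aj_\ell(Z_s)\in H^1\big(G_{k(s)},H^{2i-1}(X_{\ov s},\Q_\ell(i))\big).$$
One expects $aj_\ell(Z_s)$ to vanish exactly when $\nu(s)$ is torsion. Charles \cite{Ch} proved variational statements in this direction. For instance, if $H$ has no fixed part and the integral \'etale invariant vanishes at \emph{every} closed point of $S$, then $\nu=0$. He also asked for a description of the vanishing locus of the \'etale invariant, parallel to the algebraicity theorem for the zero locus of $\nu$ \cite{BP}.

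We take up this question for the larger locus $\{aj_\ell(Z_s)=0\}$, where the integral $\ell$-adic invariant is only required to be torsion. The torsion points of an abelian variety show that this locus need not be algebraic. The natural statement is therefore of Manin--Mumford type: the locus should be Zariski dense in a subvariety only if the variation of $\nu$ along it comes from an abelian scheme.

\bigskip

We need three definitions to state the results. First, let $S(\ell,e)$ be the set of $s\in S(\ov k)$ such that $k(s)$ has at least one place above $\ell$ with absolute ramification index at most $e$. It contains all points of degree at most $e$ over $\Q$, and all points whose residue field is unramified at $\ell$. No condition of integrality or of good reduction is imposed.

Next, let $T\subset S_{\ov k}$ be an irreducible subvariety. Choose a connected finite \'etale cover $T^\circ$ of its smooth locus on which the algebraic monodromy group of $H$ is connected. Let $V_T$ be the smallest sub-local system of $H|_{T^\circ}$ such that $[\nu]$ dies in $H^1(T^\circ,H/V_T)$. It is a subvariation of Hodge structures, and on $T^\circ$ a multiple of $\nu$ is the sum of a section of the Jacobian fibration $J(V_T)$ and of a constant.

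Finally, we say that $\nu$ \emph{has no singularities} if $S$ has a compactification $\ov S$ with normal crossing boundary such that $[\nu]$ vanishes on $U\cap S(\C)$ for some neighborhood $U$ of each boundary point. This is automatic if $S$ is projective or if the boundary is a smooth divisor, see \cite{BFNP}.

\begin{thm}\label{main}
There is an integer $N\geq1$, depending only on $X$, $S$ and $Z$, with the following property. Let $\ell\nmid N$ and $e\geq 1$. Let $T\subset S_{\ov k}$ be an irreducible subvariety in which the points $s\in S(\ell,e)$ with $aj_\ell(Z_s)=0$ are Zariski dense.
\begin{itemize}
\item[(i)] Every irreducible constituent of $V_T\otimes\C$ has rank at most $4\dim T$.
\item[(ii)] If $\nu$ has no singularities, then $V_T$ is of type $\{(-1,0),(0,-1)\}$, so that $J(V_T)$ is an abelian scheme. Moreover the bound in (i) improves to $2\dim T$.
\end{itemize}
\end{thm}

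The same argument applies to algebraic equivalence.

\begin{thm}\label{griff}
Let $\ell\nmid N$ and $e\geq1$. Let $T\subset S_{\ov k}$ be an irreducible subvariety in which the points $s\in S(\ell,e)$ with $Z_s$ torsion modulo algebraic equivalence are Zariski dense. Then every irreducible complex subvariation $M$ of $V_T\otimes\C$ satisfies $\dim M/F^{-1}M\leq 2\dim T$. If $\nu$ has no singularities, then $\dim M/F^{-1}M\leq\dim T$.
\end{thm}

In the comparison theorems of \cite{Ch}, taken up to torsion, we can now replace the set of all closed points by a Zariski dense set of rational points, in the following cases.

\begin{cor}\label{comp}
Assume that $S$ is geometrically connected and that, for some $\ell\nmid N$ and some $e$, the points $s\in S(\ell,e)$ with $aj_\ell(Z_s)=0$ are Zariski dense in $S$. Assume one of the following.
\begin{itemize}
\item[(a)] $\nu$ has no singularities, and a very general fiber of $H$ has no nonzero Hodge substructure of type $\{(-1,0),(0,-1)\}$.
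\item[(b)] All irreducible constituents of $H_\C$ under the connected algebraic monodromy group have rank greater than $4\dim S$.
\end{itemize}
Then $[\nu]=0$. In particular $\nu$ is torsion if $H$ has no fixed part, or if $\nu$ is torsion at one complex point.
\end{cor}

The theorems of Ceresa and Griffiths produce nontrivial cycles outside a countable union of subvarieties, which could contain all algebraic points. In bounded degree, it is enough to remove a single proper closed subset.

\begin{thm}\label{appl}
Consider one of the following families.
\begin{itemize}
\item[(i)] $S$ is the moduli space of curves $C$ of genus $g\geq4$ with a level $3$ structure. The cycle is the Ceresa cycle $C-[-1]_*C$, where $C$ is mapped to its Jacobian by $x\mapsto(2g-2)x-K_C$.
\item[(ii)] $S$ parametrizes the smooth hypersurface sections of a fixed, sufficiently large degree of a smooth projective variety of dimension $2n\geq4$ over $k$. The cycle is the restriction of a cycle of codimension $n$ with nonzero primitive rational cohomology class.
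\end{itemize}
For almost all $\ell$ and all $e$, there is a dense Zariski open $U\subset S$ such that $aj_\ell(Z_s)\neq0$ for all $s\in U(\ell,e)$. If $g\geq8$ in (i), or $n\geq 3$ in (ii), we can choose $U$ so that these cycles also have infinite order modulo algebraic equivalence.
\end{thm}

\paragraph{Remark.} These results do not settle the general conjectures discussed in \cite{Ch}. They say nothing about isolated zeros of $\nu$, and we do not know how to remove the bound on the ramification.

\bigskip

Let us compare with earlier work. When $S$ is a curve and the geometric monodromy has perfect Lie algebra, the uniform open image theorem of Cadoret and Tamagawa \cite{CT} controls the points of bounded degree. It relies on the theorems of Faltings, and its analogue in higher dimension is conjectural. The method of Lawrence and Venkatesh \cite{LV} works in higher dimension, for integral points over a fixed number field. For sections of abelian schemes, the relative Manin--Mumford theorem of Gao and Habegger \cite{GH} needs no restriction on the points. For Ceresa cycles, Kerr and Tayou \cite{KT} treat the positive-dimensional part of the torsion locus of $\nu$. The Northcott property of Gao and Zhang \cite{GZ} implies that, for $g\geq 3$, curves of bounded degree whose Ceresa cycle is torsion \emph{in the Chow group} are not Zariski dense. Heights are not known to vanish under our \'etale hypothesis, and they need not vanish for algebraically trivial cycles.

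Our proof is local at $\ell$. We follow a point together with a string of its Frobenius conjugates. Bounded ramification places these strings in a quasi-compact rigid space, even when the points approach the boundary. Their closure yields an analytic germ of horizontal sections which is stable under Frobenius, hence under the cocharacter defined by the weights. The orbits of this cocharacter are algebraic curves, and the Ax--Schanuel theorem applies to them.

Several ingredients have precedents. The use of Frobenius conjugates comes from proofs of the Manin--Mumford conjecture \cite{Bu,PR}; see \cite{DS} for recent work on unramified points of a fixed abelian variety. Esnault and Kerz \cite{EK} use weights to constrain Galois-stable analytic subvarieties. The combination of $\ell$-adic periods with Ax--Schanuel appears in \cite{LV,Do}. That transversality makes Hodge loci atypical in high level is an idea of \cite{BKU}.

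\section{Preliminary results on Abel--Jacobi maps}

The cycle $Z$ defines an extension of admissible variations of mixed Hodge structures
\begin{equation}\label{ext}
0\ra H\ra E\ra\Q\ra0 .
\end{equation}
The fiber $E_s$ is the subspace of $H^{2i-1}(X_s\setminus|Z_s|,\Q(i))$ consisting of the classes whose residue is a multiple of $Z_s$. The class of (\ref{ext}) as an extension of local systems is $[\nu]$, and the class of its $\ell$-adic realization at $s$ is $aj_\ell(Z_s)$, see \cite[\S2]{Ch}. In any realization of $E$, we call a vector a \emph{lift} if it maps to $1$.

\subsection{Hodge theory}

Let $T$ be a smooth connected complex variety mapping to $S$, on which the algebraic monodromy group $G$ of $E$ is connected. The image of $G$ in $\mathrm{GL}(H_t)$ is semisimple \cite[4.2.9]{De1}. The kernel is a linear subspace $V$ of $\mathrm{Hom}(\Q,H_t)=H_t$. Since $G/V$ is semisimple, $V$ is the smallest sub-local system modulo which (\ref{ext}) splits. The group $G$ is normal in the generic Mumford--Tate group \cite{An}, so $V$ is a subvariation of Hodge structures. With the theorem of the fixed part, this justifies the description of $V_T$ given above. By \cite[1.13]{De2}, $V_\C$ is a direct sum of complex subvariations which are irreducible as local systems.

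For a complex subvariation $M\subset H_\C$ with orthogonal complement $M^\perp$, put $E_M=E_\C/M^\perp$ and give it the image filtration. For $\eps\in\{0,1\}$, the lifts lying in $F^{-\eps}E_M$ form an affine subspace of the space of all lifts, of codimension
$$g_\eps(M)=\dim M/F^{-\eps}M .$$

\begin{df}
An $\eps$-family for $E_M$ is a pair $(\gamma,c)$, where $\gamma$ is a morphism $\mathrm{Spf}\,\C[[z_1,\dots,z_m]]\ra T$ centered at a point $t$, and $c\in E_{M,t}[[z]]$ is a lift whose parallel transport along $\gamma$ lies in $F^{-\eps}$. We write $\delta(\gamma)$ for the generic rank of $d\gamma$, and $o(c)$ for the dimension of the Zariski closure of $c$ in $E_{M,t}$.
\end{df}

We use the Ax--Schanuel theorem in the following form \cite[Theorem A]{BCFN}. Let $P\ra T$ be an algebraic principal $G$-bundle with a flat connection whose Galois group is $G$. Assume that $G$ is sparse, which means that no proper Lie subalgebra has algebraic hull $\mathrm{Lie}\,G$. Let $W\subset P$ be an algebraic subvariety, and let $\mathcal V$ be an irreducible analytic subvariety of the intersection of $W$ with a leaf. If $\mathcal V$ has Zariski dense image in $T$, then $\dim W\geq\dim\mathcal V+\dim G$.

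A connected group whose radical is unipotent is sparse. Indeed, a Zariski dense subalgebra contains the derived algebra, and $G/[G,G]$ is a vector group.

\begin{prop}\label{AS}
Assume that the algebraic monodromy group $G_M$ of $E_M$ is connected and contains all translations by $M$. Let $(\gamma,c)$ be an $\eps$-family with $\gamma$ Zariski dense in $T$. Then
\begin{equation}\label{ineq}
g_\eps(M)\leq\dim T+o(c)-\delta(\gamma).
\end{equation}
If moreover $\eps=0$ and $o(c)\leq1$, then $M=F^{-1}M$.
\end{prop}

\begin{proof}
Put $d=\dim T$ and $o=o(c)$, and let $O$ be the Zariski closure of $c$. In the bundle of frames of $E_M$, let $P$ be the Zariski closure of the leaf through the identity of $E_{M,t}$. The connection is regular, so $P$ is a principal $G_M$-bundle with Galois group $G_M$. This group has radical $M$ and acts transitively on lifts. Hence
$$\{(p,x)\in P\times O:\ p(x)\in F^{-\eps}\}$$
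has dimension $d+\dim G_M+o-g_\eps(M)$. Let $W$ be the closure of its image in $P$. The horizontal lift of $\gamma$ factors through an irreducible component of the analytic germ cut out by $W$ on the leaf. This component has dimension at least $\delta(\gamma)$ and Zariski dense image in $T$. The Ax--Schanuel theorem gives (\ref{ineq}).

Now let $\eps=0$ and $h=\dim F^{-1}M/F^0M$. We first recall why the locus where a flat section $x$ lies in $F^0$ has codimension at most $h$ at each of its points $t_1$ (compare \cite[\S5.3]{Vo}). Choose a local holomorphic splitting $F^0\oplus A\oplus B$ of $E_M$ with $F^0\oplus A=F^{-1}$, and write $x=f+\alpha+\beta$. Along any curve through $t_1$ on which $\alpha=0$, transversality gives $\nabla\beta\equiv0$ modulo $F^{-1}$. This is a linear differential equation for $\beta$, and $\beta(t_1)=0$, so $\beta=0$ on the curve. The locus is thus cut out near $t_1$, as a set, by the $h$ equations $\alpha=0$.

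Assume $o\leq1$. Consider the analytic germ of pairs $(t',x)\in T\times O$ such that $x$ lies in $F^0$ at $t'$. Let $Q$ be an irreducible component through which $(\gamma,c)$ factors. Every nonempty open subset of $Q$ has Zariski dense image in $T$, and $Q\ra O$ has generic rank $o$. The previous paragraph, applied at a general point of $Q$, gives $\dim Q\geq o+d-h$.

If $Q\ra T$ has generic rank $\dim Q$, then (\ref{ineq}) at a general point of $Q$ gives $g_0(M)\leq h$. Otherwise $o=1$, the rank is $\dim Q-1\geq d-h$, and the whole curve $O$ lies in $F^0$ along the image of an open subset of $Q$. We then apply (\ref{ineq}) to one fixed point of $O$, and again get $g_0(M)\leq h$. This means that $M=F^{-1}M$.
\end{proof}

The curves produced below will not be Zariski dense, but they will pass through generic points.

\begin{prop}\label{dich}
Assume that $T$ is defined over $\ov k$, and let $M\subset V_\C$ be an irreducible subvariation. Let $(\gamma,c)$ be an $\eps$-family in one variable $z$, with $o(c)\leq1$, whose center $t$ is generic over $\ov k$. Then at least one of the following holds.
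\begin{itemize}
\item[(i)] $g_\eps(M)\leq\dim T$, and if $\eps=0$ then $M=F^{-1}M$.
\item[(ii)] $c\in (F^{-\eps}E_{M,t})[[z]]$.
\end{itemize}
\end{prop}

\begin{proof}
Let $T'$ be a connected finite \'etale cover of a resolution of the Zariski closure of $\gamma$, chosen so that the algebraic monodromy group of $E$ on $T'$ is connected. The arc $\gamma$ lifts to $T'$. Let $G'\subset G_M$ be the algebraic monodromy group of $E_M$ on $T'$.

The group $G'$ is normal in $G_M$. To see this, spread out $T'\ra T$ over $\ov k$. This makes $T'$ a fiber of a morphism $\mathcal T\ra\mathcal B$ of smooth connected varieties, with a map $\mathcal T\ra T$ which is dominant because $t$ is generic. After shrinking $\mathcal B$, the morphism is a topological fibration. The image of $\pi_1(T')$ is then normal in $\pi_1(\mathcal T)$, whose image has finite index in $\pi_1(T)$.

Since $M$ is irreducible, $G'\cap M$ is $M$ or $0$. In the first case $\gamma$ is not constant, and Proposition \ref{AS} on $T'$ gives (i). In the second case $G'$ commutes with the translations, so it acts trivially on $M$. It is then contained in $M$, hence trivial. Therefore $E_\C\ra E_M$ factors through the coinvariants of $\pi_1(T')$. These form a constant variation, by the theorem of the fixed part \cite{SZ} applied to the dual of $E$. The filtration of $E_M$ is thus constant along $\gamma$, which gives (ii).
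\end{proof}

\subsection{\'Etale cohomology}\label{etale}

We first choose models. Fix a compactification $\ov S$, taking the one in the definition if $\nu$ has no singularities. Over the closure of an irreducible subvariety of $S$, compactify the family, blow up $|Z|$, and apply the semistable reduction theorem of \cite{ALT}. We obtain the following data.
\begin{itemize}
\item A smooth projective alteration $\ov{S'}$ of this closure, and a strict normal crossing divisor whose complement $S'$ maps to $S$.
\item A projective morphism $f:\ov{X'}\ra\ov{S'}$, where $\ov{X'}$ is smooth with a strict normal crossing divisor, which is semistable. This means that it is log smooth, and that locally the boundary coordinates of $\ov{S'}$ pull back to products of disjoint sets of coordinates.
\item A union of horizontal boundary components whose complement, over the generic point of $S'$, is proper and birational over $X\setminus|Z|$.
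\end{itemize}
Let $f^\circ$ be the restriction of $f$ to this complement, over $S'$. Then $E|_{S'}$ is a sub-local system of $R^{2i-1}f^\circ_*\Q(i)$.

By noetherian induction, we can choose finitely many $S'$ so that each point of $S(\ov k)$ lifts, over an extension of bounded degree, to a point at which some $S'\ra S$ is quasi-finite. Enlarge $k$, and spread out all these data over $\mathcal O_k[1/N]$. We take $N$ divisible by the discriminant of $k$ and by all primes up to $2\dim X+2$.

Let $\ell\nmid N$. Fix an embedding $\ov k\subset\ov\Q_\ell$, and extend it to an isomorphism $\C\simeq\C_\ell$. We use the logarithmic case of the comparison theorem of Faltings (\cite[Theorems 2.6 and 6.2]{Fa1}, see also \cite[\S6]{Fa2}). It says that the relative logarithmic de Rham cohomology of $f$ is a filtered logarithmic $F$-isocrystal associated with $R^{2i-1}f^\circ_*\Q_\ell$, and that sub-local systems are associated with subobjects. The de Rham comparison is compatible with pull-backs and cycle classes. So the subobject associated with $E_\ell$ is the canonical extension $\cE$ of the de Rham realization of $E$, with its Hodge filtration.

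\bigskip

We now make this explicit near a boundary stratum. A \emph{chart} is an affine open subset of the formal model of $\ov{S'}$, with \'etale coordinates $x_1,x_2,\dots$ such that the boundary is $x_1\cdots x_r=0$. We allow $r=0$. Let $D$ be the generic fiber of $\{x_1=\dots=x_r=0\}$. The \emph{tube} of the chart is
$$\{|x_1|,\dots,|x_r|<1\}\simeq D\times\{|x|<1\}^r .$$
Covering each stratum of the special fiber, we see that finitely many tubes cover $S'(\ov\Q_\ell)$.

Fix a chart, and work over a finite extension $K$ of the completion of $k$, with residue field $\mathbb F_q$. Let $\Fr$ be the $K$-linear lift of the $q$-power Frobenius given by $x_j\mapsto x_j^q$, and let $\Phi:\Fr^*\cE\ra\cE$ be the Frobenius structure. Let $N_1,\dots,N_r$ be the residues along $D$, which are nilpotent, and write $N_a=\sum a_jN_j$. The derivations $\partial/\partial x_j$, $j>r$, define a connection $\nabla_D$ on $\cE|_D$.

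On the tube there is a unique isomorphism $\iota:\mathrm{pr}^*(\cE|_D)\ra\cE$ which is the identity along $D$ and carries $\nabla_D+\sum N_j\,dx_j/x_j$ to $\nabla$. It exists formally because the residues are nilpotent, and it converges by Dwork's argument (see \cite{Ke}). By uniqueness it commutes with $\Phi$. Put
$$Y=D\times\{|y|=1\}^r,\qquad \cN=\Big(\mathrm{pr}^*(\cE|_D),\ \nabla_D+\sum N_j\frac{dy_j}{y_j},\ \Phi\Big),$$
with $\Fr(y_j)=y_j^q$. Then $\cN$ is a convergent $F$-isocrystal without singularities. For $y\in Y$ and $u=(u_1,\dots,u_r)$ with $|u_j|<1$, let $uy$ be the point of the tube with the same projection to $D$ and with $x_j=u_jy_j$. Then $\iota$ identifies $\cN_y$ with $\cE_{uy}$. For a fixed $u$ with nonzero entries, this identification is horizontal.

For a point $\bar y$ of the reduction of $Y$, let $\sE_{\bar y}$ be the $\C_\ell$-space of horizontal sections of $\cN$ on the residue polydisc of $\bar y$. Let $\sH_{\bar y}$ be the subspace coming from $H$. The $N_j$ act on these spaces, and there is a linear isomorphism
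$$\varphi=\Phi\circ\Fr^*:\sE_{\Fr(\bar y)}\ra\sE_{\bar y}.$$
If $\Fr^f(\bar y)=\bar y$, let $\sE^n_{\bar y}$ be the sum of the generalized eigenspaces of $\varphi^f$ for the eigenvalues of complex absolute value $q^{fn/2}$. We call it the part of weight $n$. Each $N_j$ lowers weights by $2$.

\begin{prop}\label{weights}
We have $\sE_{\bar y}=\bigoplus_{n\in\Z}\sE^n_{\bar y}$. For $a\in\Z_{>0}^r$, the map $N_a:\sH^0_{\bar y}\ra\sH^{-2}_{\bar y}$ is bijective. There is a unique lift $\sigma_{\bar y}(a)$ of weight $0$ killed by $N_a$. It is also the unique $\varphi^f$-invariant lift killed by $N_a$.
\end{prop}

\begin{proof}
Away from the boundary, the isocrystal attached to $H$ is overconvergent, and it is pure of weight $-1$ by \cite{KM}. This settles the case $r=0$. For $r>0$, pull the isocrystal back to the curve given by $x_j=t^{a_j}$ for $j\leq r$, the other coordinates being constant. At $t=0$, its Frobenius and monodromy are $\varphi^f$ and $N_a$ acting on $\sH_{\bar y}$. By Crew's theorem \cite[Theorem 10.8]{Cr}, the $m$-th graded piece of the monodromy filtration is pure of weight $m-1$. This gives the first two assertions.

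If $x$ is a lift of weight $0$, then $N_ax\in\sH^{-2}_{\bar y}$. Hence $x$ has a unique correction by an element of $\sH^0_{\bar y}$ which is killed by $N_a$. Uniqueness makes the result invariant under $\varphi^f$. Conversely, an invariant lift has weight $0$.
\end{proof}

The last characterization shows that $\sigma_{\bar y}(a)$ is compatible with $\varphi$ and with the action of $\mathrm{Gal}(\ov\Q_\ell/K)$.

Let $s\in S'(\ov\Q_\ell)$ be a point of the tube whose field has ramification index at most $e$. Assume that $K$ contains a root $\varpi=\ell^{1/e!}$. We can then write uniquely
\begin{equation}\label{dec}
s=uy,\qquad u_j=\varpi^{a_j},\qquad a\in\Z_{>0}^r,\qquad y\in Y .
\end{equation}
Let $w(s)\in\cN_y$ be the value of $\sigma_{\bar y}(a)$ at $y$, and put $v(s)=\iota(w(s))\in\cE_s$.

\begin{prop}\label{hodge}
If $E_{\ell,s}$ splits as a local Galois representation, then $v(s)\in F^0$. If $Z_s$ is torsion modulo algebraic equivalence, then $v(s)\in F^{-1}$.
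\end{prop}

\begin{proof}
Evaluate the comparison isomorphism at the $A_{\rm cris}$-valued lift of $s$ given by $x_j\mapsto[x_j(s)^\flat]$. The multivalued horizontal sections of $\cE$ have the form $\iota\exp(-\sum\log(x_j)N_j)c$, with $c$ horizontal on a residue polydisc of $D$. At this lift they take values with coefficients in $B_{\rm st}$. This shows that $E_{\ell,s}$ is semistable, and identifies $D_{\rm st}(E_{\ell,s})\otimes\C_\ell$ with $\sE_{\bar y}$. The identification respects Frobenius, and the monodromy operator becomes a nonzero multiple of $N_a$.

Choose the branch of the logarithm with $\log\ell=0$, so that $\log x_j(s)=\log y_j$. The map from $D_{\rm st}$ to $D_{\rm dR}=\cE_s$ is then evaluation at $y$ followed by $\iota$. A Galois splitting gives a lift which is Frobenius invariant, is killed by the monodromy and lies in $F^0$. By Proposition \ref{weights}, this lift is $v(s)$.

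Now assume that a multiple of $Z_s$ is algebraically trivial. Over a finite extension, it is the image under a correspondence of a point $P$ of a Jacobian $A$ with semistable reduction. So the Kummer extension $E_P$ of $\Q_\ell$ by $V_\ell A$ maps to $E_{\ell,s}$, nontrivially on the quotient $\Q_\ell$. The monodromy of $D_{\rm st}(V_\ell A)$ is bijective from weight $0$ to weight $-2$ \cite{CI}. As before, $D_{\rm st}(E_P)$ therefore has an invariant lift killed by the monodromy, and its image is a nonzero multiple of $v(s)$. Since $D_{\rm dR}(E_P)$ equals its own $F^{-1}$, we get $v(s)\in F^{-1}$.
\end{proof}

\section{Proof of the theorems}

Put $\eps=0$ for Theorem \ref{main} and $\eps=1$ for Theorem \ref{griff}. We may assume that $\dim T>0$. The conclusions do not change if $T$ is replaced by a variety which is generically finite over it. After increasing $e$, we may thus assume that $T$ is a subvariety of one of the $S'$.

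Each of the given points comes with an embedding of $\ov k$ in $\ov\Q_\ell$ for which its ramification is bounded. These embeddings have finitely many restrictions to a number field of definition of $T$. After passing to a Zariski dense subset and conjugating the points over that field, we may use a single embedding. Zariski density is preserved, because a proper subvariety has only finitely many conjugates. We may also assume that all the points lie in one tube.

By Proposition \ref{hodge}, we now have a Zariski dense set $\Sigma\subset T(\ov\Q_\ell)$, contained in one tube, of points with ramification index at most $e$ and with $v(s)\in F^{-\eps}$. Choose the field $K$ of section \ref{etale} so that it contains $\varpi$ and a field of definition of $T$.

\subsection{Frobenius conjugates and weights}

Given $s_*=u_*y_*\in\Sigma$, write $\sE=\sE_{\bar y_*}$. Using the map $y\mapsto u_*y$, we view $\sE$ as the space of horizontal sections of $\cE$ near $s_*$. We write $c^n$ for the component of weight $n$ of $c\in\sE$. The next proposition is the main step.

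\begin{prop}\label{germ}
There is a point $s_*\in\Sigma$, which can be taken in any given dense open subset of $T$, with the following property. There are a polydisc $B$ over $\C_\ell$ and analytic maps
$$s:B\ra T,\qquad t,\,a:B\ra\C_\ell^r,\qquad c:B\ra\sE,$$
whose values at the center are $s_*$, $0$, the vector $a_*$ given by (\ref{dec}), and $\sigma_{\bar y_*}(a_*)$, such that:
\begin{itemize}
\item[(a)] for all $\xi\in B$, the vector $c(\xi)$ is a lift killed by $N_{a(\xi)}$, and the horizontal section $\exp(N_{t(\xi)})c(\xi)$ lies in $F^{-\eps}$ at $s(\xi)$;
\item[(b)] $s(B)$ is Zariski dense in $T$;
\item[(c)] there is a vector field $\partial$ on $B$ with $\partial t=0$, $\partial a=0$ and $\partial c^n=nc^n$ for all $n$;
\item[(d)] if $\delta$ is the generic rank of $ds$, each of the maps $t$ and $a$ takes its values in an affine subspace of dimension at most $\delta$.
\end{itemize}
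\end{prop}

\begin{proof}
\emph{Step 1: strings of conjugates.} Let $\tau\in\mathrm{Gal}(\ov\Q_\ell/K)$ lift the $q$-power Frobenius. The fields $K(s)$, $s\in\Sigma$, have absolute ramification index at most some $e_1$. Put $\rho=\ell^{-1/e_1}$. For $s=uy\in\Sigma$ we have $|u_j|\leq\rho$, and each coordinate of $y$ is within $\rho$ of its Teichm\"uller representative. So $\tau y$ and $\Fr(y)$ lie in the same residue polydisc, at distance at most $\rho$.

For $m\geq0$, let $\cA_m$ be the rigid space over $K$ of tuples
$$\big(u,\ a,\ (y_0,[w_0]),\dots,(y_m,[w_m])\big),$$
with $|u_j|\leq\rho$, $|a_j|\leq1$, $y_n\in Y$ and $[w_n]\in\mathbb P(\cN_{y_n})$, subject to the following conditions.
\begin{itemize}
\item For all $n$, the point $uy_n$ lies in the closure of $T$ in $\ov{S'}$, the vector $\iota(w_n)$ lies in $F^{-\eps}\cE_{uy_n}$, and $N_aw_n=0$.
\item For $n<m$, the point $y_{n+1}$ lies in the residue polydisc of $\Fr(y_n)$, at distance at most $\rho$. Parallel transport from $y_{n+1}$ to $\Fr(y_n)$, followed by $\Phi$, sends $[w_{n+1}]$ to $[w_n]$.
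\end{itemize}
Since $\rho<1$, both $\iota$ and this parallel transport are analytic on the domains involved. The space $\cA_m$ is quasi-compact, so its Zariski topology is noetherian. Note that $u$ and $a$ are now independent analytic variables.

Each $s\in\Sigma$ defines a point $\alpha_m(s)\in\cA_m(\ov\Q_\ell)$: take $u$ and $a$ as in (\ref{dec}), and put $y_n=\tau^ny$ and $w_n=\tau^nw(s)$. There are two maps $p,p':\cA_{m+1}\ra\cA_m$, which forget the last and the first pair. Since $\tau$ fixes $u$ and $a$,
\begin{equation}\label{shift}
p(\alpha_{m+1}(s))=\alpha_m(s),\qquad p'(\alpha_{m+1}(s))=\tau\alpha_m(s).
\end{equation}

Choose an ultrafilter on $\Sigma$ which contains the complement of every proper closed subvariety of $T_{\ov\Q_\ell}$. We say ``almost all $s$'' with respect to it. Let $\cZ_m$ be the smallest reduced closed $K$-subspace of $\cA_m$ containing $\alpha_m(s)$ for almost all $s$. It is irreducible, and any proper closed subspace of $\cZ_m$ is avoided by $\alpha_m(s)$ for almost all $s$. By (\ref{shift}), both $p$ and $p'$ map $\cZ_{m+1}$ into $\cZ_m$.

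\smallskip
\emph{Step 2: a germ stable under Frobenius.} Near $\alpha_m(s)$, normalize $w_0$ to be a lift. Let $c\in\sE_{\bar y}$ be the horizontal section with value $w_0$ at $y_0$. This defines a germ of analytic map
$$\chi=(u,a,c):(\cZ_m,\alpha_m(s))\ra\C_\ell^{2r}\times\sE_{\bar y}.$$
Its differential has the same rank as $(du,\ da,\ \nabla w_0 \bmod w_0)$, which is defined on all of $\cZ_m$. Let $n_m$ be the generic value of this rank. Call a point of $\cZ_m$ \emph{good} if it is smooth and the rank there is $n_m$. The good points form a nonempty Zariski open subset defined over $K$. At a good point $\alpha_m(s)$, the image of $\chi$ is a smooth germ $\cG(s)$ of dimension $n_m$, onto which $\chi$ is a submersion. The same holds at the conjugates $\tau^n\alpha_m(s)$, and we denote the corresponding germs by $\cG(\tau^ns)$.

The map $\chi$ on $\cZ_{m+1}$ is $\chi\circ p$, so $n_{m+1}\leq n_m$. Choose $m$ with $n_{m+1}=n_m$. Choose $s_*$ in the given open set so that $\alpha_m(s_*)$ and $\alpha_{m+1}(s_*)$ are good. The definition of $\cA_{m+1}$ gives
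$$\chi\circ p=(1,1,\varphi)\circ\chi\circ p' .$$
Near $\alpha_{m+1}(s_*)$, the maps $\chi\circ p$ and $\chi\circ p'$ therefore both have constant rank $n_m$. Their images lie in the smooth germs $\cG(s_*)$ and $\cG(\tau s_*)$, which have dimension $n_m$, so the images equal these germs. Hence
$$(1,1,\varphi)\,\cG(\tau s_*)=\cG(s_*).$$
The same argument applies to each conjugate of $s_*$. Choose $f\geq1$ so that $\tau^f$ fixes $\alpha_m(s_*)$. We conclude that $\cG=\cG(s_*)$ is stable under the linear map $(1,1,\varphi^f)$.

\smallskip
\emph{Step 3: weights.} The elements of $\mathrm{GL}(\sE)$ which fix $\sigma_{\bar y_*}(a_*)$ and preserve the formal germ of $\cG$ form an algebraic subgroup. It contains $\varphi^f$, hence the Zariski closure of the group generated by the semisimple part of $\varphi^f$. This closure is cut out by the multiplicative relations among the eigenvalues. Each such relation gives an additive relation among their weights. So the closure contains the cocharacter $\lambda\mapsto(c\mapsto\sum\lambda^nc^n)$.

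The vector field generating this cocharacter is therefore tangent to $\cG$. Let $B$ be a small polydisc around $\alpha_m(s_*)$ in $\cZ_m$, defined over a finite extension of $K$. Lifting the vector field along the submersion $\chi$ gives $\partial$. Put $s=uy_0$ and $t_j=\log(u_j/u_{*j})$. This proves (c).

We have $uy_0=u_*y'$, where $y'$ is obtained from $y_0$ by multiplying the coordinates $y_j$ by $u_j/u_{*j}$. The form of the connection on $\cN$ shows that $\exp(N_t)c$ takes the value $w_0$ at $y'$. This proves (a).

If $s(B)$ were not Zariski dense, it would lie in a proper closed subvariety of $T$ defined over $K$. As $\cZ_m$ is irreducible, almost all points of $\Sigma$ would lie in this subvariety, contrary to the choice of the ultrafilter. This proves (b).

\smallskip
\emph{Step 4: the boundary parameters.} Write $a(s)\in\Z^r$ for the vector attached to $s\in\Sigma$ by (\ref{dec}). Let $R$ be the group of $\mu\in\Z^r$ such that $\mu\cdot a(s)$ is bounded on some set of the ultrafilter. For $\mu\in R$, the integer $\mu\cdot a(s)$ is the same for almost all $s$. So $\mu\cdot a$ and $u^\mu$ are constant on $B$. Hence each of $t$ and $a$ lies in an affine space of dimension $b=r-\mathrm{rk}\,R$. It remains to show that $b\leq\delta$.

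By resolution of singularities \cite{Te}, choose a smooth modification of $\cZ_m$ on which the functions $x_j(uy_0)$, $j\leq r$, cut out a divisor with strict normal crossings. There is an affinoid containing preimages of almost all the $\alpha_m(s)$ on which
$$x_j(uy_0)=\text{unit}\cdot\prod_l z_l^{\,n_{jl}},$$
where the $z_l$ are equations of the components. Let $I$ be the set of $l$ such that $|z_l|$ tends to $0$ along the ultrafilter. Units of an affinoid algebra have bounded valuation. So any $\mu$ orthogonal to the columns of $(n_{jl})$ indexed by $I$ belongs to $R$, and these columns have rank at least $b$.

The $z_l$, $l\in I$, cannot generate the unit ideal, so they have a common zero. Taking residues at that point, we find that $b$ of the forms $d\log x_j(uy_0)$ are independent. Thus $\delta\geq b$, which proves (d).
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{griff}}

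Apply Proposition \ref{germ} with $s_*$ in the smooth locus of $T$. After shrinking $B$, lift $s$ to $T^\circ$. Let $M$ be an irreducible complex subvariation of $V_T\otimes\C$. The filtered connection $E_M$ on $T^\circ$ is algebraic, so the isomorphism $\C\simeq\C_\ell$ lets us view it over $\C_\ell$. Since $\eps$-families are formal objects, they can be transferred in the same way.

Let $\beta^n(\xi)$ be the image of $\exp(N_{t(\xi)})c^n(\xi)$ in the space of horizontal sections of $E_M$ near $s_*$. By (b) and Baire's theorem, the points $\xi$ for which $s(\xi)$ is generic over $\ov k$ are dense in $B$. Fix such a point, and follow the formal integral curve of $\partial$ through it. By (a) and (c), this gives an $\eps$-family in one variable $z$, centered at $s(\xi)$, whose vector is
$$\sum_n \exp(nz)\,\beta^n(\xi).$$
The Zariski closure of this vector has dimension at most $1$, so Proposition \ref{dich} applies. If its first alternative holds for one such $\xi$, we get
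\begin{equation}\label{sharp}
g_\eps(M)\leq\dim T,\qquad\text{and } M=F^{-1}M \text{ if } \eps=0 .
\end{equation}

Suppose that the second alternative holds for all these $\xi$. The series $\exp(nz)$ are linearly independent, so $\beta^0(\xi)$ lies in $F^{-\eps}$ at $s(\xi)$. By density this is true on all of $B$. Thus $(s,\beta^0)$ is an $\eps$-family whose first component is Zariski dense in $T^\circ$.

The vector $c^0(\xi)$ is a lift of weight $0$ killed by $N_{a(\xi)}$. By Proposition \ref{weights}, we can shrink $B$ so that $N_{a(\xi)}:\sH^0\ra\sH^{-2}$ is bijective for all $\xi$. Then $c^0(\xi)$ is a rational function of $a(\xi)$, and $\beta^0$ is a rational function of $(t,a)$. By (d), we have $o(\beta^0)\leq2\delta$. Proposition \ref{AS} gives
$$g_\eps(M)\leq\dim T+2\delta-\delta\leq2\dim T .$$

If $\nu$ has no singularities, the same is true of its pull-back to $S'\subset\ov{S'}$. So some lift in $\sE$ is killed by all the $N_j$, and so is its component of weight $0$. By uniqueness, this component equals $c^0(\xi)$ for all $\xi$. Then $\beta^0$ is constant, and Proposition \ref{AS} gives (\ref{sharp}).

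We have shown that $g_\eps(M)\leq2\dim T$ in all cases, and that (\ref{sharp}) holds if $\nu$ has no singularities. For $\eps=1$, this is Theorem \ref{griff}.

For $\eps=0$, apply the result to $M$ and to its complex conjugate $\ov M$. As the weight is $-1$, we have $\mathrm{rk}\,M=g_0(M)+g_0(\ov M)$. This gives both rank bounds in Theorem \ref{main}. If $\nu$ has no singularities, then $V_T\otimes\C$ equals its own $F^{-1}$, since each irreducible summand does. By Hodge symmetry, $V_T$ is of type $\{(-1,0),(0,-1)\}$. \qed

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{comp}]
Apply Theorem \ref{main} to $T=S_{\ov k}$. Either hypothesis forces $V_T=0$. So $[\nu]$ vanishes on a finite \'etale cover of $S$, hence on $S$. By the theorem of the fixed part, a multiple of $\nu$ is a constant section of the Jacobian of the fixed part of $H$. The last assertion follows.
\end{proof}

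\begin{proof}[Proof of Theorem \ref{appl}]
We may replace the cycle by a multiple and shrink $S$ to make the family flat. We show that the conclusions of Theorems \ref{main}(i) and \ref{griff} fail for $T=S$.

In case (i), let $M$ be the complexified primitive part of $\bigwedge^3H_1(C)$, twisted to have weight $-1$. It is irreducible under $\mathrm{Sp}_{2g}$. The component of $[\nu]$ in $M$ is nonzero, as it is computed by the Johnson homomorphism \cite{Ha}. Hence $M\subset V_T\otimes\C$. We have
$$\dim S=3g-3,\qquad \mathrm{rk}\,M=\binom{2g}{3}-2g,\qquad \dim M/F^{-1}M=\binom g3 .$$
The rank exceeds $4\dim S$ for $g\geq4$, and the last number exceeds $2\dim S$ for $g\geq8$.

In case (ii), let $L$ be the hyperplane class, $m$ the degree, and $M$ the complexified vanishing cohomology. For large $m$ it is nonzero, and its monodromy is Zariski dense in the symplectic group \cite[5.10]{De3}. The component of $[\nu]$ in $M$ is nonzero on a Lefschetz pencil, by Griffiths' computation \cite[\S8.2]{Vo}. Again $M\subset V_T\otimes\C$.

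Put $d_m=m^{2n}L^{2n}/(2n)!$, so that $\dim S\sim d_m$. For a smooth section $X_s$, Riemann--Roch and the conormal sequence give
$$\chi(\mathcal O_{X_s})\sim-d_m,\qquad \chi(\Omega^1_{X_s})\sim(2^{2n}-2n-1)\,d_m .$$
By the Lefschetz theorem, the part of the cohomology which is not vanishing has bounded dimension. So the vanishing parts of $H^{0,2n-1}$ and $H^{1,2n-2}$ have dimensions asymptotic to $d_m$ and $(2^{2n}-2n-1)d_m$. Since $2^{2n}-2n-1\geq11$, we get $\mathrm{rk}\,M>4\dim S$ for large $m$. If $n\geq3$, both spaces contribute to $M/F^{-1}M$, whose dimension then exceeds $2\dim S$.
\end{proof}

\end{document}
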